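\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Fr}{Fr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\def\PP{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\kk{\mathbf{k}}
\def\KK{\mathbf{K}}
\def\Kb{\overline{\mathbf{K}}}
\def\ff{\mathfrak{f}}

\begin{document}

\begin{center}
\LARGE Geometric uniform boundedness for morphisms of projective varieties in positive characteristic
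\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\paragraph{Abstract.}
We prove a geometric form of the Morton--Silverman uniform boundedness conjecture, in every dimension, for tame polarized morphisms over function fields with algebraically closed constant field of characteristic $p$. For morphisms of $\PP^N$ of degree $d$ with $p>d^N$, isotrivial periodic subvarieties are the only obstruction to bounding the number of rational preperiodic points in terms of $p$, $N$, $d$ and the gonality. We apply this to dynatomic cycles and to the gonality of dynatomic curves.

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $K$ an extension of $k(t)$ of degree at most $\gamma$. Let $\phi:\PP^N\to\PP^N$ be a morphism of degree $d\ge2$ defined over $K$. Hutz \cite{Hutz} proved that the dynatomic cycles of $\phi$ are effective and deduced that arbitrarily large primitive periods occur over $\overline K$. This paper concerns the periodic points that are rational over $K$. Over number fields, Morton and Silverman \cite{MS} conjectured that the number of rational preperiodic points is bounded independently of $\phi$. Over $K$ there can be infinitely many, because $\phi$ may be constant along a subvariety. We prove that for $p>d^N$ nothing else goes wrong: a bounded iterate of $\phi$ sends all $K$-rational preperiodic points into a bounded number of isotrivial periodic subvarieties (Theorem \ref{main}). In particular, if there is no such subvariety of positive dimension, then
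\[
\#\{P\in\PP^N(K): P\text{ is preperiodic}\}\le C(p,N,d,\gamma)
\]
(Corollary \ref{count}), and the gonalities of the dynatomic curves of $\phi$ tend to infinity (Corollary \ref{gon}).

The results hold on more general varieties, in the following setting.

\begin{defn}
A \emph{polarized system} is an integral projective variety $X$ with a morphism $\phi:X\to X$ and an ample line bundle $H$ such that $\phi^*H\cong H^{\otimes d}$, $d\ge2$. It is \emph{tame} if $X$ is geometrically integral, $\phi$ is separable, and the geometric monodromy group of $\phi$ has order prime to $p$.
\end{defn}

\begin{defn}
A polarized system over an algebraically closed field $F\supset k$ is \emph{isotrivial} if there are a polarized system $(X_0,\phi_0)$ over $k$ and a finite surjective morphism $\pi:X_{0,F}\to X$ with $\pi\phi_0=\phi^m\pi$ for some $m\geq1$. A periodic subvariety is isotrivial if its return map is. Periodic points count as isotrivial.
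\end{defn}

\begin{rem}
Tameness implies $p\nmid d$, and it is automatic if $p>d^{\dim X}$. The cover $\pi$ is needed because a non-constant abelian variety can be an inseparable quotient of a constant one \cite{MB}.
\end{rem}

Finiteness theorems without uniformity over function fields are due to Baker \cite{Baker} on $\PP^1$, and to Chatzidakis and Hrushovski \cite{CH} and Gauthier and Vigny \cite{GV} in higher dimension. Uniform bounds were proved by Doyle and Poonen \cite{DP} for $z^d+c$, by Doyle and Faber \cite{DF} for some other one-parameter families on $\PP^1$, and by Looper \cite{Looper} for polynomials under the $abcd$ conjecture. Over complex function fields, Ji and Xie \cite{JX} treat all one-parameter families on $\PP^1$ and, outside a proper subvariety, bifurcating one-parameter families on $\PP^N$. Looper and Yap \cite{LY}, and then Gao and Gu \cite{GG}, bound the torsion of traceless abelian varieties in characteristic $0$. Over number fields, R.~Zhang \cite{RZhang} treats $z^d+c$ for $d\ge4$. Our theorem allows any dimension and any number of parameters. It does not cover wild maps, and its constant is ineffective and depends on $p$.

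In Section \ref{structure} we pass to an ultraproduct of counterexamples and classify the tame systems whose rational preperiodic points become Zariski dense (Theorem \ref{special}). We differentiate these points with respect to $t$. Ramification of $\phi$ forces the derivatives to be tangent to infinitely many divisors, and then the whole orbit descends under Frobenius. Systems with too little ramification are analyzed through their fundamental groups. In Section \ref{bounded} we treat the abelian varieties that appear and prove the main theorem. Section \ref{consequences} contains the applications.

Several ideas come from elsewhere. Playing equidistribution against rationality at bad places goes back to Hindry and Silverman \cite{HS}. It is combined with ultrafilters and Weil restriction in \cite{LY}. Proposition \ref{equi} is a uniform version of Yuan's equidistribution theorem \cite{Yuan} (see \cite{Faber,Gubler} for function fields) and of S.~Zhang's inequality \cite{Zhang}. Lemma \ref{tangent} adapts Jouanolou's theorem \cite{Jou} and the Monge--Segre--Wallace criterion, and the function $\nu$ of Section \ref{proofspecial} is Thurston's orbifold. Lemma \ref{descent} builds on the use of Harder--Narasimhan filtrations by R\"ossler \cite{Ros} and Yuan \cite{YuanH}.

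\section{Systems with many rational preperiodic points}\label{structure}
The classification has four steps.
\begin{enumerate}
\item Establish the closure properties of polarized and isotrivial systems.
\item Prove height estimates in an ultraproduct (Proposition \ref{equi}).
\item Restrict the ramification of a non-isotrivial system (Theorem \ref{ram}).
\item Find abelian varieties and tori in the systems that remain (Proposition \ref{pione} and Theorem \ref{special}).
\end{enumerate}
We use the following conventions for a polarized system $(X,\phi)$ over a field $F$.
\begin{itemize}
\item We take $X$ normal, of dimension $b$, with function field $L$, and put $\sigma=\phi^*$. A pair $(L,\sigma)$ arising in this way is a \emph{polarized field}.
\item A subfield containing $F$, or a finite extension, is \emph{stable} if $\sigma$ restricts, or has been extended, to it. After passing to an iterate, two finite stable extensions lie in a third: take a periodic component of the fiber product.
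\item \emph{Almost all} means all but finitely many.
\end{itemize}
Degrees are taken with respect to $H$, so $\deg\phi^*D=d\deg D$ for a divisor $D$. Periodic points are isolated, and they are Zariski dense over $\overline F$ \cite{Fak}.

\subsection{Polarized fields}

\begin{lem}\label{const}
Let $X$ be geometrically integral.
\begin{enumerate}
\item If $V\subset L^s$ is a subspace and $\sigma V\subset TV$ with $T\in\mathrm{GL}_s(F)$, then $V$ is defined over $F$. In particular, $\sigma$-invariant functions are constant.
\item A point that is generic over $F$ has Zariski dense orbit under every iterate.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\phi$ is finite, composition with $\phi$ multiplies the degree of the moving linear system of a rational map by $d$. It changes the Pl\"ucker map of $V$ only by a linear automorphism, so that map is constant. For (2), let $g_1,\dots,g_s\in L$ be linearly independent over $F$. By (1), the space of $a\in L^s$ with $\sum a_j\sigma^ng_j=0$ for all large $n$ is defined over $F$, hence zero. So the matrix $(\sigma^ng_j)$ has rank $s$ at a generic point.
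\end{proof}

\begin{lem}\label{quot}
Finite stable extensions and stable subfields of a polarized field are polarized, with the same $d$. A regular function field with an endomorphism that becomes polarized over an extension of $F$ is polarized over $F$.
\end{lem}
\begin{proof}
For finite extensions, normalize. For a subfield $E$ it suffices to treat two cases: $E$ is algebraically closed in $L$, or $L/E$ is finite. In the second case replace $L$ by the eventual value of the decreasing fields $E\,\sigma^nL$. It is finite over $\sigma^nL$, hence polarized, and now $L=E\otimes_{\sigma E}\sigma L$.

Let $W\subset X_E$ be the locus of the generic point over $E$, of dimension $r$, and $W^\sigma$ its base change by $\sigma$. In both cases $W^\sigma$ is irreducible and contains $\phi(W)$. Comparing degrees gives
\begin{equation}\label{push}
\phi_*[W]=d^r[W^\sigma].
\end{equation}
Extend $W$ to a flat family over a normal projective model of $E$. The Chow form defines a morphism on this model, generically finite by a count of transcendence degrees. Its line bundle $A$ has the class of the push-forward of $H^{r+1}$. By \eqref{push} and the projection formula, $d^r\sigma A\sim d^{r+1}A$ on a higher model. So $\mathrm{Proj}$ of the section ring of $d^rA$ is a polarized model of $E$.

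For the last claim, specialize the extension to a finite one $F'$, regard the model over $F'$ as a variety over $F$, and apply the result on subfields.
\end{proof}

\begin{lem}\label{open}
Let $Y$ be a projective variety with a finite endomorphism. An equivariant rational map $X\dashrightarrow Y$ is a morphism on a dense open set $U$ with $\phi^{-1}U=U$.
\end{lem}
\begin{proof}
The normalized graph $\Gamma$ has a finite surjective endomorphism, which is open because $\Gamma$ is normal. The fibers $\Gamma_x$ over $X$ are connected. Hence $\Gamma_x$ maps onto $\Gamma_{\phi(x)}$, and they have the same dimension. Take for $U$ the set where the fiber is finite.
\end{proof}

\begin{lem}\label{iso}
Let $F\supset k$ be algebraically closed. Isotriviality depends only on $(L,\sigma)$. If $L$ is isotrivial, then so are
\begin{enumerate}
\item its finite stable extensions,
\item its stable subfields, and
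\item any polarized field $L(u)$ with $\sigma u/u^d\in L$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that a system $X$ whose function field is a finite separable stable extension of $F(X_0)$, with $(X_0,\phi_0)$ over $k$, is defined over $k$. Define $X$ over a finitely generated field $F_1/k$, and let $\tau:F_1\to F_1[[z]]$ be Taylor expansion in a separating transcendence basis. Extend $\tau$ by the identity on $k(X_0)$ and then, uniquely, to $F_1(X)$. It commutes with $\sigma$.

Fix $j$. For a prime divisor $D$, take the largest pole order along $D$ of a coefficient of order at most $j$ of $\tau g$, for $g\in\mathcal O_{X,D}$. These numbers define an effective divisor $R$ with $\phi^*R\le R$, so $R=0$. By normality and formal GAGA, $\tau$ gives an equivariant isomorphism between the two base changes of $X$ to $F_1[[z]]$. The fields $F_1$ and $\tau F_1$ are algebraically independent over $k$. Specializing one of them to $k$ proves the claim.

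The claim shows that every polarized model of $F(X_0)$ is defined over $k$, which gives the first assertion. It also gives (1), because a purely inseparable extension of $F(X_0)$ lies in some $F\cdot k(X_0)^{1/p^e}$. For the rest we may assume $L=F(X_0)$.

In (2) we may assume the subfield $E$ is algebraically closed in $L$. Consider the Chow map of Lemma \ref{quot} as a rational map on $X_0$. By Lemma \ref{open} it sends a general periodic point to a periodic cycle. Periodic points are $k$-rational and dense in periodic subvarieties, so that cycle is defined over $k$. Hence the map is defined over $k$, and so is $E$.

In (3) we may assume $u$ is transcendental. Put $a=\sigma u/u^d$, and let $W$ be the curve over $L$ attached to $L\subset L(u)$ in Lemma \ref{quot}. For $z\in L(u)^*$ define a $\Q$-divisor $\Delta_z$ on $X_{0,F}$ whose coefficient at $D$ is $\sum_C(\deg C)\ord_C(z)/\deg W$. Here $C$ runs over the components of the special fiber of the normalized closure of $W$ over the local ring of $D$. The projection formula gives $\Delta_{\sigma z}=\phi_0^*\Delta_z$, so $(\phi_0^*-d)\Delta_u=\dv a$.

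Now $\phi_0^*-d$ is an isogeny of the variety of Weil divisor classes algebraically equivalent to zero. Otherwise $\phi_0$ would act as $[d]$ plus a translation on a quotient of the Albanese variety, and it would multiply the degree of the map to that quotient by $d^2$. So $m\Delta_u=\Delta_0+\dv c$ with $\Delta_0$ defined over $k$, $m\geq1$ and $c\in L$. Replace $u$ by $u^m/c$. Then $\dv a$ is defined over $k$, and after scaling $u$ we have $a\in k(X_0)$.
\end{proof}

The next argument follows Hindry \cite{Hindry}.

\begin{lem}\label{coset}
Let $F$ be algebraically closed, $E\subset L$ stable, $A/F$ an abelian variety, and $\beta$ an isogeny of $A$ of degree prime to $p$. If $\alpha\in A(L)$ and $\sigma\alpha=\beta\alpha$, then the locus $W$ of $\alpha$ over $\overline E$ is a translate of an abelian subvariety.
\end{lem}
\begin{proof}
The reduced identity component of the stabilizer of $W$ is defined over $F$ and preserved by $\beta$. Dividing by it, we may assume the stabilizer is finite. Then the degree of $\beta^n:W\to W^{\sigma^n}$ is at most the order of the stabilizer. By \eqref{push} this degree is $d^{n\dim W}$, so $W$ is a point.
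\end{proof}

\subsection{Heights}
Fix a non-principal ultrafilter and algebraically closed fields $k_i$ of characteristic $p$. Let $\kk$ and $\KK$ be the ultraproducts of the $k_i$ and of the $k_i(t)$. The derivation $\partial=d/dt$ of $\KK$ has kernel $\KK^p$, and $[\KK:\KK^p]=p$. An object of finite type over $\Kb$ is represented by a sequence of objects over the fields $\overline{k_i(t)}$. Heights, places and intersection numbers are computed index by index and normalized relative to $k_i(t)$. A point is \emph{$*$-preperiodic}, or \emph{$*$-torsion}, if it is represented by preperiodic, or torsion, points.

\emph{Very general} means outside a countable union of proper closed subsets. By countable saturation, a Zariski dense ultraproduct of sets of points contains very general points.

A \emph{scale} is a hyperreal $h$ with $h=0$ or $h\ge1$. The symbols $O(h)$ and $o(h)$ refer to standard constants, and $\st$ is the standard part. The elements of height $O(h)$ form an algebraically closed field $\Kb_h$, with $\Kb_0=\kk$. Put $\KK_h=\KK\cap\Kb_h$. The extension $\KK/\KK_h$ is regular, since for $h\geq1$ both fields have $p$-basis $t$.

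Fix $h\ge1$ and a variety over $\Kb_h$. A tuple $g$ of rational functions defines a nef divisor $[g]=-\min_j\dv g_j$ on suitable projective models over $k_i$. A \emph{model divisor} $\Theta$ is a rational linear combination of such $[g]$, and $\Theta(z)$ is the corresponding combination of the heights $\hgt g(z)$. Model divisors are closed under $\max$ and $\min$, and their intersection numbers are $O(h)$ by B\'ezout's theorem. Write $\ff=[1,t]$ for the class of a fiber.

\begin{lem}\label{big}
If $c=O(h)$ and $\Theta-c\ff$ is big, then $\Theta(z)\ge c-o(h)$ for very general points $z$ of height $O(h)$.
\end{lem}
\begin{proof}
Fix $\epsilon>0$ and $C$. We show that the points with $\hgt z\le Ch$ and $\Theta(z)<c-\epsilon h$ are not dense. Shrink the variety so that it is standard \'etale over $\mathbb A^n$ and the functions $g_j$ occurring in $\Theta$ are units. By Hensel's lemma, for each $z$ there is a divisor $R$ on the base, of degree $O(h)$ uniformly in $z$, with the following property: at each place $v$, the open polydisc of radius $e^{-R_v}$ lifts through $z$, and the $|g_j|_v$ are constant on it.

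Let $s\ne0$ be a section of $m(\Theta-c\ff)$, where $m$ is large and may depend on the index. Cauchy's inequality and the product formula show that a non-zero Taylor coefficient of $s$ at $z$ of order $j$ satisfies $j\deg R\ge m(c-\Theta(z))$. So the image of $\dv s$ in $\mathbb A^n$ has degree at most $C'm$ and multiplicity at least $m/C'$ at the image of each of our points, with $C'$ standard. The homogeneous ideal $I$ of a finite subset of $\PP^n$ satisfies $I^{(nj)}\subset I^j$ \cite{HH}. Hence these images lie on a hypersurface of standard degree.
\end{proof}

Let $X$ be a geometrically integral polarized system over $\KK_h$, embedded so that $\phi$ is given by forms of degree $d$. Let $x^{(n)}$ be the $n$-th iterate of these forms applied to the coordinates, and put $H_n=d^{-n}[x^{(n)}]$. By the Nullstellensatz there is a divisor $R_0$ on the base, of degree $O(h)$, with
\begin{equation}\label{tate}
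|H_{n+1}-H_n|\le d^{-n}R_0.
\end{equation}
So $H_n(P)\le Cd^{-n}h$ for all $*$-preperiodic points $P$, with $C$ independent of $n$ and $P$. For a model divisor $\Theta$, and for a Weil divisor $D$ on $X$ with closure $\overline D$, put
\[
\Lambda(\Theta)=\lim_n\st\frac{H_n^b\cdot\Theta}{h\deg X},\qquad
\hat h(D)=\lim_n\st\frac{H_n^b\cdot\overline D}{h\deg X}.
\]
By \eqref{tate} the limits exist, with error $O(d^{-n})$. For fixed $X$, the constant for $\Theta$ depends only on the degrees on $X$ of the tuples defining it. The projection formula gives $\hat h(\phi_*D)=d^b\hat h(D)$ and $\hat h(\phi^*D)=\hat h(D)$. Hence $\hat h$ is either zero or positive on all the prime divisors of a grand orbit, and it is zero on periodic ones.

\begin{prop}\label{equi}
\mbox{}
\begin{enumerate}
\item For a very general $*$-preperiodic point $P\in X(\Kb)$ we have $\Theta(P)=\Lambda(\Theta)h+o(h)$.
\item Let $Z\subset X\times\PP^m$ be geometrically integral over $\KK_h$. Suppose its generic fiber over $X$ has dimension $r\geq0$, degree $\delta$ and Chow form $\Ch$. If $(P,y)\in Z$ is very general, $P$ is $*$-preperiodic and $\hgt y=O(h)$, then
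\[
(r+1)\delta\hgt y\ge\Lambda([\Ch])h-o(h).
\]
\item For non-zero $g\in\KK_h(X)$ we have $\Lambda([1,g])\ge\hat h((\dv g)^+)$. Suppose $\hat h$ vanishes on every component of $\dv g$. Then for each $\epsilon>0$ there is a set of $O(h)$ places outside which $g(P)$ has at most $\epsilon h$ zeros and poles, for $P$ as in (1).
\end{enumerate}
\end{prop}
\begin{proof}
We use Siu's criterion \cite[Theorem 2.2.15]{Laz}: if $A$ and $B$ are nef in dimension $e$ and $A^e>eA^{e-1}B$, then $A-B$ is big.

(1) Write $\Theta=A-B$ with $A,B$ nef. Adding fibers to $A$, we may assume $c=(\Lambda(\Theta)-\epsilon)h>0$. For an integer $M$,
\[
(MH_n+A)^{b+1}-(b+1)(MH_n+A)^b(B+c\ff)\ge(b+1)M^bH_n^b(\Theta-c\ff)-CM^{b-1}h,
\]
with $C$ independent of $M$ and $n$. So for one large $M$ and all large $n$, the divisor $MH_n+\Theta-c\ff$ is big. Lemma \ref{big} gives $\Theta(P)\ge c-o(h)$. Let $\epsilon\to0$, and repeat with $-\Theta$.

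(2) Let $A=[y]$ and $e=b+r+1$. The push-forward of $A^{r+1}$ to a model of $X$ is $[\Ch]$, so $(MH_n+A)^e\ge\binom eb M^bH_n^b[\Ch]$. Also
\[
e(MH_n+A)^{e-1}\ff=(r+1)\tbinom eb M^b\delta\deg X+O(M^{b-1}).
\]
Conclude as in (1).

(3) The inequality holds because $H_n$ is nef. For the second claim fix $n$, and consider the vertical components $V$ of a normal model with $H_n^bV>0$. They satisfy $H_n^bV\ge d^{-nb}$ and $\sum\ord_V(g)^+H_n^bV=O(h)$. So there is an effective divisor $R$ on the base, of degree $O(h)$, such that $\Theta=\max(0,\dv g-R)$ contains none of them. Then $H_n^b\Theta$ comes only from the zeros of $g$ on $X$. Hence $\Lambda(\Theta)=O(d^{-n})$, with a constant independent of $R$. Apply (1), and do the same for $1/g$.
\end{proof}

\begin{defn}
A \emph{witness} is a geometrically integral polarized system over $\KK$, with $p\nmid d$, whose set $S$ of $*$-preperiodic $\KK$-points is Zariski dense.
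\end{defn}

By Lemmas \ref{quot} and \ref{open}, polarized models of stable subfields of a witness are witnesses. For a tuple $g$ in $L$, put $L_g=\KK(\sigma^ng:n\ge0)$.

\begin{lem}\label{orbit}
Let $P\in S$ be very general and $F_j=\FF_p(g(\phi^nP):n\ge j)$. Then $F_0$ is finitely generated, and separable algebraic over each $F_j$. The field $L_g$ has a polarized model over a subfield of $F_0$, and $P$ maps to a generic $F_0$-point of that model.
\end{lem}
\begin{proof}
Let $F$ be the field of definition of the ideal of $\KK$-relations among the $\sigma^ng$. It lies in any field of definition of $(X,\phi,g)$, so it is finitely generated. Every tail of the orbit of $P$ is dense, so $F\subset F_j$ for all $j$. The field $F(\sigma^ng:n\ge0)$ is polarized by Lemma \ref{quot}. Evaluation at $P$ identifies it with $F_0$, and identifies its image under $\sigma^j$ with $F_j$. Hence $[F_0:F_j]$ is a power of $d$.
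\end{proof}

Call a scale $h$ \emph{admissible} if $L\Kb$ is finite over a stable subfield that has a polarized model over $\Kb_h$. If $0$ is admissible, then $X$ is isotrivial.

\begin{lem}\label{scale}
A non-isotrivial witness has an admissible scale $h$ such that no scale $o(h)$ is admissible. Moreover, $L$ is finite over a stable subfield with a polarized model over $\KK_h$.
\end{lem}
\begin{proof}
Let the tuple $a$ generate a field of definition of $(X,\phi)$. Choose an admissible $h'$ for which the locus $V$ of $a$ over $\Kb_{h'}$ has the largest dimension. Let $F$ be the algebraic closure of the field of definition of $V$. The model $Y$ over $\Kb_{h'}$ belongs to a family over $F$ whose parameters are independent of $a$ over $F$. So $X$ has a generically finite equivariant map to the general member, and we may take $Y$ over $F$. Thus the scale $h$ of the generators of $F$ is admissible. If $h''=o(h)$ were admissible, the locus of $a$ over $\Kb_{h''}$ would contain $V$ and so equal it. This would give $F\subset\Kb_{h''}$, a contradiction.

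The coordinates of $Y$ have height $O(h)$ at very general points of $S$. So do the coefficients $g$ of their minimal polynomials over $L$. Apply Lemma \ref{orbit} to $g$.
\end{proof}

\subsection{Ramification}
In this subsection, divisors denoted by $D$ are prime.

\begin{defn}
A divisor is \emph{exceptional} if its backward orbit is finite, and \emph{free} if it is not a branch divisor of any iterate. It is \emph{horizontal} if its valuation is trivial on every stable subfield of transcendence degree less than $b$.

We write $D'\prec D''$ if there are embeddings $\tau',\tau'':L\to\overline L$ over the ground field, agreeing on some $\sigma^nL$, and a valuation $w$ of $\overline L$, such that
\begin{enumerate}
\item $w\tau'$ and $w\tau''$ define $D'$ and $D''$, and
\item the inertia groups of $w$ over $\tau'L$ and $\tau''L$ have indices $e'<e''$, both prime to $p$, in the group they generate.
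\end{enumerate}
\end{defn}

An exceptional divisor satisfies $\phi^{m*}D=d^mD$ for some $m$, so there are finitely many. Any other divisor has an infinite backward chain of distinct preimages. Almost all members of such a chain are free, since a forward orbit meets the chain in a finite set. Horizontality is constant on grand orbits.

\begin{thm}\label{ram}
A non-isotrivial witness has no free horizontal divisors $D'\prec D''$.
\end{thm}

The proof takes three lemmas.

\begin{lem}\label{reduce}
If Theorem \ref{ram} fails, there are a scale $h\ge1$, a witness $X$ over $\KK_h$, and linearly independent $\psi_1,\dots,\psi_s\in\KK_h(X)$ with $1+\sum\psi_j=0$, with the following properties. Here $\Psi=\{\sigma^n\psi_j\}$, and $\mathcal A$ is the set of zeros and poles of elements of $\Psi$.
\begin{enumerate}
\item No scale $o(h)$ is admissible, and $L=\KK(\Psi)$.
\item Almost all $D\in\mathcal A$ lie in one grand orbit $\mathcal O$, are horizontal, and satisfy $D\prec D''$ for some $D''$.
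\item There is $P_0\in S$, generic over a field of definition, such that for infinitely many $n$ some $\psi_j(\phi^nP_0)$ is not in $\KK^p$.
\end{enumerate}
\end{lem}
\begin{proof}
The relation $\prec$ passes to preimages of equal depth of two free divisors. If $L$ is finite over a stable subfield, then almost all divisors restrict to divisors on a model of the subfield, with the same inertia groups. By going far along backward chains, the hypothesis therefore passes to that subfield. So we may assume that $X$ is defined over $\KK_h$, with $h$ as in Lemma \ref{scale}. The divisor $D'$ is then defined over $\KK_h$, because its grand orbit contains a ramification divisor.

The divisors $\phi^{n*}D'$ generate a group of infinite rank, while the class group of a normal variety over a finitely generated field is finitely generated \cite[Chapter 2]{Lang}. So some non-constant function has its divisor in the backward orbit of $D'$. Its translates under $\sigma$ generate a group of infinite rank modulo constants. Hence some pairwise non-proportional monomials in them are linearly dependent. Normalizing a minimal relation gives $1+\sum\psi_j=0$.

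Since $\psi_1$ has a horizontal zero, $L$ is finite over $L_\psi$. The model of $L_\psi$ given by Lemma \ref{orbit}, normalized over $\KK_h$, satisfies (1) and (2).

The field $F_0$ of Lemma \ref{orbit} is finitely generated and not contained in $\kk$. So there is a largest hyperinteger $e$ with $F_0\subset\KK^{p^e}$. Compose the inclusion of $F_0$ in $\KK$ with the $p^e$-th root. This gives a new witness, of scale $h/p^e$, with a point $P_0$. Property (3) holds because $F_0$ is separable over every $F_j$.

The old system is the normalized base change of the new one by $x\mapsto x^{p^e}$. This multiplies heights by $p^e$, so (1) holds for the new system. Since $\KK^{p^e}$ is separably closed in $\KK$, divisors stay irreducible under this base change and their inertia groups in the monodromy of $\phi^n$ are unchanged. So (2) holds as well.
\end{proof}

Fix such an $X$. We use absolute differentials, so $\Omega_L$ has dimension $b+1$ and contains $dt$. Let $Z$ be a reduced closed $L$-subvariety of the projective space of derivations of $L$. Its geometric points are derivations $\eta:L\to\overline L$, up to scaling. Call $Z$ \emph{invariant} if $\eta\in Z$ exactly when $\eta|_{\sigma L}\in\sigma Z$.

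Given a valuation $w$ of $\overline L$ above $D$, call $\eta$ \emph{integral} if $w(\eta\mathcal O_{X,D})\ge0$. Call $D$ \emph{tangent} to $Z$ if $w(\eta\pi_D)>0$ for all such $w$ and all integral $\eta\in Z$, where $\pi_D$ is a uniformizer.

\begin{lem}\label{tangent}
Let $Z$ be invariant. If almost all poles of the forms $d\psi/\psi$, $\psi\in\Psi$, are tangent to $Z$, then all these forms vanish on $Z$.
\end{lem}
\begin{proof}
Let $\mathcal N\subset\Omega_L$ be the space of forms vanishing on $Z$. We claim that for almost all tangent $D$, the form $d\pi_D$ lies in the reduction of $\mathcal N$ at $D$. If not, the conormal points $[d\pi_D]$ of infinitely many offending $D$ are dense in an irreducible subvariety $T$ of the projectivized cotangent bundle, and $T$ dominates $X$. Let $E$ be its function field and $\theta\in\Omega_L\otimes E$ the tautological form. By generic flatness of the closure of $Z$, the form $\theta$ vanishes on the set $Z_E$.

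We show that $E/L$ is separable. At $[d\pi_D]$, the kernel of $\Omega_X\to\Omega_T$ lies in the kernel of $\Omega_X\to\Omega_D$, which is spanned by $d\pi_D$. So if $E/L$ is inseparable, then $\theta$ is zero in $\Omega_E$. Write $\theta=dx_0+\sum_{j=1}^bu_jdx_j$ in a $p$-basis of $L$, so that $E=L(u)$. Then $\Omega_E$ is spanned by the $2b$ elements $dx_j,du_j$ with $j\ge1$, and $\sum du_j\wedge dx_j=0$. Its dual is an isotropic subspace of a symplectic space of dimension $2b$. This contradicts $\dim\Omega_E\ge b+1$. Thus $Z_E$ is reduced and $\theta\in\mathcal N\otimes E$, contrary to the choice of $T$. The claim follows.

The classes of the $d\psi/\psi$ in $\Omega_L/\mathcal N$ therefore have at most simple poles, along a fixed finite set of divisors. So they span a finite-dimensional $\KK$-space $V$. Since $\phi$ is separable, $\sigma$ is bijective on $V$. Apply Lemma \ref{const} to the $L$-linear relations among a basis of $V$. It shows that $L\otimes V\to\Omega_L/\mathcal N$ is injective. But $\sum\psi_j\,(d\psi_j/\psi_j)=0$, and the $\psi_j$ are linearly independent. Hence each $d\psi_j/\psi_j$ lies in $\mathcal N$. The translates of the relation give the same for all of $\Psi$.
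\end{proof}

The \emph{jet} of a point $P\in X(\KK)$ is the derivation $g\mapsto\partial(g(P))$, and $\phi$ carries it to the jet of $\phi(P)$. The closures of the sets of jets of $\phi^nP_0$, $n\ge j$, stabilize as $j$ grows. The components of the limit are defined over $\KK_h$ and permuted by $\phi$. By Lemma \ref{const} they dominate $X$.

Let $Z$ be the generic fiber of one component, of dimension $r$ and degree $\delta$. Pass to an iterate that fixes the component, keeping $\Psi$, $\mathcal A$ and $\mathcal O$. Then $Z$ is invariant, since it embeds linearly in $(\sigma Z)_L$, which has the same Hilbert polynomial.

Regard the Chow form $\Ch$ of $Z$ as a function of $r+1$ elements of $\Omega_L$. Scale it so that one coefficient in a basis $dt,dx_1,\dots,dx_b$ is $1$. If $r=0$, take $\Ch(dt)=1$. Invariance gives
\[
\Ch(\sigma^n\theta_0,\dots,\sigma^n\theta_r)=\lambda_n\,\sigma^n\Ch(\theta_0,\dots,\theta_r),\qquad\lambda_n=\prod_{j<n}\sigma^j\lambda_1\in L^*.
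\]
Let $C$ be the divisor whose coefficient at $D$ is the least order of a coefficient of $\Ch$ in a basis of $\Omega_{X,D}$. Then
\begin{equation}\label{contr}
B_n=\dv\lambda_n+\phi^{n*}C-C=\sum_{j<n}\phi^{j*}B_1
\end{equation}
is effective. If $D$ does not occur in $B_n$, then the forms pulled back from $\Omega_{X,\phi^nD}$ have no common zero on the reduction of $Z$ at $D$. In that case, any $\eta\in Z$ that is integral on $\sigma^n\mathcal O_{X,\phi^nD}$ is integral on $\mathcal O_{X,D}$.

\begin{lem}\label{nocontr}
No divisor of $\mathcal O$ occurs in any $B_n$.
\end{lem}
\begin{proof}
\emph{Case 1: $\hat h>0$ on $\mathcal O$.}
For general $P\in S$, the tuple $(1,\partial x_j(P),\partial x_j(\phi^nP))_j$ has height $O(h)$, uniformly in $n$. It corresponds to a linear embedding of $Z$ whose Chow form has $1$ and $\lambda_n$ among its coefficients. By Proposition \ref{equi}(2), $\Lambda([1,\lambda_n])$ is bounded. By Proposition \ref{equi}(3) and \eqref{contr}, it is at least $n\hat h(B_1)-2\hat h(|C|)$. So $\hat h(B_1)=0$, as required.

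\emph{Case 2: $\hat h=0$ on $\mathcal O$.}
A member of $\mathcal A$ outside $\mathcal O$ is exceptional, so $\hat h=0$ on $\mathcal A$. If $r=0$, then $\lambda_1=1$, $C\le0$ and $\phi^*C\ge C$. Taking degrees gives $C=0$ and $B_n=0$. It remains to rule out $r\ge1$.

Let $Z_\infty$ be the section of $Z$ by $dt=0$. Take $g_1,\dots,g_M\in\Psi$ generating $L$. The forms $dt$ and $dg_j/g_j$ embed $Z$ in $\PP^M$. Let $\Ch_\infty$ be the Chow form of $Z_\infty$ in this embedding. We show that $\Lambda([\Ch_\infty])=0$.

Fix $\epsilon>0$. By Proposition \ref{equi}(3) there is a squarefree polynomial $\rho(t)$ of degree $O(h)$ such that the $g_j(P)$ have at most $\epsilon h$ finite zeros and poles away from its roots, for very general $P\in S$. Choose a standard $T$ such that $\max_j|v(g_j(P))|>T$ at no more than $\epsilon h$ places $v$. For $a\in\Z^M$ with all $|a_j|\le T$, put $\xi_a=\rho^{|a|^2}\prod_jg_j^{-2a_j}$. Consider the tuple
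\[
y=\Bigl(\xi_a(P),\ \xi_a(P)\Bigl(\frac{\partial g_j(P)}{g_j(P)}-a_j\frac{\partial\rho}{\rho}\Bigr)\Bigr)_{a,j}.
\]
Let $v$ be a root of $\rho$ at which $c=(v(g_j(P)))_j$ lies in this box. Then $v(\xi_a(P))=|a-c|^2-|c|^2$ has a strict minimum at $a=c$. The differences of logarithmic derivatives have at most simple poles, and for $a=c$ they have no pole at $v$. So $y$ and $\xi(P)$ have the same norm at $v$. The same holds at infinity, and wherever $\rho$ and the $g_j(P)$ are units. Each remaining place contributes at most $1$. Hence $\hgt y\le\hgt\xi(P)+2\epsilon h$.

The tuple $y$ corresponds to another linear embedding of $Z$. Restrict its Chow form to the coordinates with a fixed $a$, taking $\xi_adt$ as the first linear form. This shows that its coefficients include $\xi_a^{(r+1)\delta}$ times those of $\Ch_\infty$. Apply Proposition \ref{equi} to a point of $S$ whose jet is very general in our component. We get $\Lambda([\Ch_\infty])\le2(r+1)\delta\epsilon$, so $\Lambda([\Ch_\infty])=0$.

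The ratios of the coefficients of $\Ch_\infty$ thus have height $o(h)$ at very general points of $S$. By Lemma \ref{orbit} and Lemma \ref{reduce}(1), applied before passing to an iterate, they lie in a stable subfield $E$ of transcendence degree less than $b$. So the linear relations among the $dg_j/g_j$ on $Z_\infty(\overline L)$ are defined over $\overline E$, where horizontal valuations are trivial.

Choose finitely many elements of $\Psi$ whose logarithmic differentials form a basis of the linear forms on $Z_\infty(\overline L)$. As $M$ was arbitrary, every $d\psi/\psi$ is a combination of these with coefficients integral at all horizontal divisors. Hence almost all poles of the $d\psi/\psi$ are tangent to $(Z_\infty)_{\rm red}$, which is invariant. By Lemma \ref{tangent}, these forms vanish on $Z_\infty$. Together with $dt$ they span $\Omega_L$, so $Z_\infty$ is empty, a contradiction.
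\end{proof}

\begin{proof}[Proof of Theorem \ref{ram}]
Let $D\prec D''$ lie in $\mathcal O$. We may take $\tau'$ to be the inclusion. Let $\eta\in Z$ be integral at $w$, and extend it to the separable closure of $L$. The variety $\sigma^nZ$ is defined over $\sigma^nL$, so invariance shows that $\eta|_{\tau''L}$ belongs to $\tau''Z$. By Lemma \ref{nocontr}, $\eta$ is integral on $\tau''\mathcal O_{X,D''}$. It is then integral on both strict henselizations.

These are tamely ramified, of degrees $e'<e''$, over their intersection. So their uniformizers satisfy $u'\pi'^{e'}=u''\pi''^{e''}$, where $u'$ and $u''$ are units of the respective rings. Logarithmic differentiation gives
\[
w(\eta\pi'/\pi')\ge-w(\pi'')>-w(\pi').
\]
Thus $D$ is tangent to $Z$. By Lemma \ref{tangent}, every $d\psi_j$ vanishes on $Z$. This holds for each component, so $\partial\psi_j(\phi^nP_0)=0$ for all $j$ and all large $n$. This contradicts Lemma \ref{reduce}(3).
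\end{proof}

\subsection{Unramified systems}
Write $\pi_1'$ for the maximal prime-to-$p$ quotient of the geometric fundamental group. We need three results.

\begin{thm}\textup{(\cite{SGA,Org})}\label{cite1}
For a smooth connected variety, $\pi_1'$ is topologically finitely generated. In a smooth family with geometrically connected fibers, it is constant over a dense open subset of the base.
\end{thm}

\begin{thm}\textup{(\cite{GW})}\label{cite2}
A totally disconnected locally compact group with a contractive automorphism is the direct product of a torsion group and finitely many groups of $\Q_\ell$-points of unipotent groups, for various primes $\ell$.
\end{thm}

\begin{thm}\textup{(L.~Lafforgue, Deligne, Abe, Kedlaya; see \cite{KedII})}\label{cite3}
Let $\mathcal W$ be an irreducible lisse $\overline\Q_\ell$-sheaf with determinant of finite order on a smooth variety over a finite field of characteristic $p$. Its Frobenius eigenvalues are algebraic and have absolute value $1$ at every place not above $p$. For each place above $p$ there is an irreducible overconvergent $F$-isocrystal with the same eigenvalues.
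\end{thm}

In dimension greater than one, the last assertion is the main theorem of the preprint \cite{KedII}. The other facts about isocrystals used below are in \cite{KedN}.

\begin{prop}\label{pione}
Let $X$ be a tame polarized system of positive dimension over $\overline\FF_p$. Suppose that $\phi$ is unramified in codimension one outside a totally invariant divisor $D_0$, possibly empty. Let $U$ be the smooth locus of $X-D_0$. Then an open subgroup of $G=\pi_1'(U)$ maps onto some $\Z_\ell$.
\end{prop}
\begin{proof}
We first reduce to $D_0\ne\emptyset$. If $D_0$ is empty, $\phi$ lifts to a tame polarized morphism of $\PP(\mathcal O\oplus H)$, ramified only along the two sections. The proposition for this system gives a cover of the $\mathbb G_m$-torsor of $H$ over $U$ with $H^1(\,\cdot\,,\Q_\ell)\ne0$. The group of the fiber is central, so we may take this cover to be the torsor over a cover $U'$ of $U$. Since $U'$ contains a complete curve, $c_1(H)\ne0$ there. The Gysin sequence gives $H^1(U',\Q_\ell)\ne0$.

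So assume $D_0\ne\emptyset$. By purity, $\phi^{-1}U\to U$ is \'etale, and $\phi^{-1}U$ is open in $U$ with complement of codimension at least two. By tameness, $\phi_*:G\to G$ is injective with open image. Let $\mathcal C$ be the subgroup of elements whose images under $\phi_*^n$ tend to $1$. Fitting's lemma, applied to the quotients of $G$ by fully invariant open subgroups, shows that $\mathcal C$ is closed and $G=\mathcal C\rtimes\bigcap_n\phi_*^nG$; compare \cite{Reid}.

For $\ell\mid d$, the $\ell$-part of an inertia group along $D_0$ is a copy of $\Z_\ell$ inside $\mathcal C$, since $\phi^n$ has ramification index $d^n$ there. Apply Theorem \ref{cite2} to the direct limit of $\mathcal C$ under $\phi_*$. It shows that $\mathcal V=\Hom_{\rm cont}(\mathcal C,\Q_\ell)$ is non-zero and finite-dimensional.

Define everything over a finite field. The arithmetic fundamental group acts on $\mathcal C$ by conjugation, so $\mathcal V$ is a lisse sheaf, and $\phi^*\mathcal V\cong\mathcal V$. It suffices to show that each irreducible constituent $\mathcal W$ has finite geometric monodromy. Indeed, the affine action of the semidirect product $G$ on the dual of $\mathcal V$ then has infinite, virtually unipotent image.

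After an iterate and a constant twist, $\phi^*\mathcal W\cong\mathcal W$ and $\det\mathcal W$ has finite order. Let $\mathcal E$ be one of the isocrystals of Theorem \ref{cite3}. The locus where its Newton polygon jumps is closed and totally invariant. It contains no divisor, since $U$ has no exceptional divisor, so removing it does not change the fundamental group.

Suppose $\mathcal E$ has more than one slope, and let $\mathcal S$, of rank $s$, be the first step of the slope filtration. Up to a constant twist, $\det\mathcal S$ corresponds to a $p$-adic character $\chi$, and $\phi^*\chi=\chi$ by Chebotarev's theorem. Pull-back by $\phi$ multiplies the Swan conductors \cite{Kato} along $D_0$ of the finite quotients of $\chi$ by $d$, because $\phi$ is tame. So these conductors vanish, and a power of $\chi$ is unramified on the smooth locus of $X$. Restrict to a general complete intersection curve. The Lefschetz theorem and unramified class field theory show that $\chi$ is geometrically finite.

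Hence $\det\mathcal S$ is overconvergent. By full faithfulness, so is its inclusion in $\bigwedge^s\mathcal E$. Then $\mathcal S\otimes\det\mathcal S$, the kernel of $\mathcal E\otimes\det\mathcal S\to\bigwedge^{s+1}\mathcal E$, is overconvergent. This contradicts irreducibility.

So all slopes are zero, and the eigenvalues are roots of unity by Kronecker's theorem. Their degrees over $\Q_\ell$ are bounded, hence so are their orders. The theorems of Chebotarev and Burnside now show that $\mathcal W$ has finite monodromy.
\end{proof}

\subsection{Proof of the classification}\label{proofspecial}

\begin{defn}
A polarized field over $\Kb$ with $p\nmid d$ is \emph{special} if, after passing to an iterate, it has a finite stable extension with a chain of stable subfields $F_0\subset F_1\subset\dots\subset F_s$, ending at that extension, such that
\begin{enumerate}
\item $F_0$ is a compositum $\Kb(Y)\,\Kb(A)$, where $Y$ is a polarized system over $\kk$ and $A$ is an abelian variety on which $\sigma$ acts by an isogeny $\beta$, and
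\item each $F_{j+1}$ is finite over $F_j$, or is $F_j(u)$ with $\sigma u/u^d\in F_j$.
\end{enumerate}
\end{defn}

\begin{lem}\label{join}
Finite stable extensions and composita of special fields are special. One can always take $F_0=\Kb(Y\times A)$.
\end{lem}
\begin{proof}
Put all the fields into one finite stable extension. An invariant subvariety of $Y\times Y'$ is defined over $\kk$, since its periodic points are dense. An invariant subvariety of $A\times A'$ is a coset by Lemma \ref{coset}, and we take a periodic point as its origin. The two chains can then be stacked.

For the last claim, let $A^c$ be the largest abelian subvariety of $A$ isogenous to a constant one. Absorb the $\Kb/\kk$-image of $A$ into $Y$ and replace $A$ by $A/A^c$. This changes $F_0$ by a finite extension. The locus over $\overline{\Kb(Y)}$ of the generic point of $A$ is a coset of some $A_1$, by Lemma \ref{coset}. By Lemma \ref{iso}(1), $A/A_1$ is dominated by a constant variety. So it is a quotient of a constant Albanese variety, and therefore zero.
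\end{proof}

\begin{thm}\label{special}
Every tame witness is special over $\Kb$.
\end{thm}
\begin{proof}
We use induction on $b$, and we may assume $X$ is not isotrivial. A stable subfield that is algebraically closed in $L$ is tame, because its monodromy group is a quotient of that of $\phi$. So the compositum $E$ of all stable subfields of transcendence degree less than $b$ is special. We may assume that $E$ itself has transcendence degree less than $b$. It is then algebraically closed in $L$, and the horizontal divisors are those trivial on $E$. Replacing $X$ by a normalized graph, we may assume it has a morphism to a polarized model of $E$.

\emph{The orbifold.} Let $D$ be horizontal and not exceptional. Define $\nu(D)$ as the ramification index of $\phi^n$ along a free divisor mapping to $D$. Two such divisors can be moved to the same depth, and unequal indices would give a pair $D'\prec D''$. So $\nu$ is well defined by Theorem \ref{ram}, and $\nu(\phi D)=e_D\nu(D)$, where $e_D$ is the ramification index of $\phi$.

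The set where $\nu>1$ is a finite union of forward orbits. Suppose one of them, $(D_n)$, is infinite. For large $n$, all preimages of $D_{n+1}$ are unramified and so lie in this set. Since $\phi$ is injective on a cofinite part of the set, $\phi^*D_{n+1}=D_n$ for large $n$. Then $\deg D_n\to0$, which is absurd. So $\nu=1$ on almost all divisors.

\emph{Covers of the fiber.} Extend $\sigma$ to $\overline L$. Let $V$ be the normalized reduced geometric generic fiber, over $\overline E$, and $D_0$ the divisor on it coming from the exceptional divisors. Let $\mathcal M$ be the maximal Galois prime-to-$p$ extension of $L\overline E$ whose ramification indices outside $D_0$ divide $\nu$. By tameness, Abhyankar's lemma and the equation for $\nu$, we have $\sigma\mathcal M=\mathcal M$.

Let $\mathcal M_j$ be the compositum of the subextensions of degree at most $j$. It is finite over $L\overline E$ by Theorem \ref{cite1}, and it is preserved by $\sigma$ and by $\Aut(\overline L/L)$. Let $V_j$ be the normalization of $V$ in $\mathcal M_j$, and $U_j$ its smooth locus outside $D_0$. For large $j$ the extension $\mathcal M/\mathcal M_j$ is unramified on $U_j$, so its group is $\pi_1'(U_j)$. The map $V_j\to V_j^\sigma$ induced by $\sigma$ is then unramified outside $D_0$ and has monodromy prime to $p$.

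Spread this out over a model of $E$ of finite type over a finite field. On a dense open subset, the fibers of $V_j$ are well defined up to isomorphism, and they keep these properties and the group $\pi_1'(U_j)$. By Hrushovski's theorem \cite{Var}, some point of this open set is sent by the map induced by $\sigma$ to one of its Frobenius conjugates. Its orbit is then periodic and stays in the open set, as in \cite{Fak}. Proposition \ref{pione} applies to the return map on its fiber. So $H^1(U_j,\Q_\ell)\ne0$ for large $j$. By Kummer theory there are two cases.

\emph{Case 1: the lattice $\mathcal O(U_j)^*/\overline E^*$ is non-zero.}
The group $\Aut(\overline L/L\Kb)$ acts on the lattice through a finite quotient. The corresponding extension $\widetilde L$ of $L\Kb$ is stable, because $\sigma$ is injective on the lattice. Taking norms, we find $u_1,\dots,u_r\in\widetilde L$ generating a sublattice of finite index. Their horizontal zeros and poles are exceptional. So, after an iterate, each $\sigma u_i/u_i^d$ has none, and it lies in the algebraic closure $\widetilde E$ of $E\Kb$ in $\widetilde L$. Thus $E'=\widetilde E(u_1,\dots,u_r)$ is special.

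\emph{Case 2: the Albanese variety $A$ of $V_j$ is non-zero.}
Put $r=\dim V_j$. The induced map $\beta:A\to A^\sigma$ is an isogeny of degree prime to $p$, since its composite with the trace is $[d^r]$. Consider the stable Faltings height over the function field $E\Kb/\Kb$, with its polarization. It is preserved by $\beta$ and multiplied by $d$ under $\sigma$. So it is zero, and $A$ and $\beta$ are defined over $\Kb$ \cite{MB}.

Let $x$ be the generic point of $V_j$ and $c$ the zero-cycle cut out by $r$ general members of the polarization. Let $\alpha\in A(\overline L)$ be the class of $d^r((\deg c)x-c)$. The projection formula gives $\sigma\alpha=\beta\alpha$, so $L\Kb(\alpha)$ is a finite stable extension. By Lemmas \ref{coset} and \ref{join}, $E'=E\Kb(\alpha)$ is special.

In both cases the algebraic closure of $E'$ is larger than $\overline E$, and it is preserved by the original $\sigma$ and by $\Aut(\overline L/L)$. Its intersection with $L$ is therefore a stable subfield of the same transcendence degree. By the definition of $E$ this degree is $b$. Hence $L\Kb$ is special.
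\end{proof}

\section{Rational preperiodic points come from boundedly many isotrivial subvarieties}\label{bounded}
Theorem \ref{special} leaves only the abelian variety to be understood. For an abelian variety $A$ over a function field with constant field $k$, let $A^c$ be the largest abelian subvariety that is geometrically isogenous to one defined over $k$.

\subsection{Abelian varieties}

\begin{lem}\label{diff}
Let $h\geq1$, and let $A/\KK_h$ be an abelian variety whose $*$-torsion $\KK$-points are dense. For $m$ prime to $p$, the different of $\KK'=\KK(A[m])$ over $\KK$ has degree $o(h)$.
\end{lem}
\begin{proof}
Let $\tau\ne1$ lie in the Galois group. For a place $v$ of $\KK'$, put $\iota_v=\min_{v(y)\ge0}v(\tau y-y)$ if $\tau$ fixes $v$, and $\iota_v=0$ otherwise. The different is the sum of the divisors $\iota$ over all such $\tau$. By Castelnuovo's inequality, $\KK'$ has genus $O(h)$. So, by Riemann--Roch, $\iota$ is a model divisor, and there is $c\in\KK'$ of height $O(h)$ with $v(c)=\iota_v$ whenever $\iota_v>0$.

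Put $\delta_v(y,y')=v(y-y')-\min(0,v(y))-\min(0,v(y'))$. For functions on $A$ over $\KK'\cap\Kb_h$, write $z\approx z'$ if
\[
\sum_v\bigl(\iota_v-\delta_v(z(P),z'(P))\bigr)^+=o(h)
\]
for very general $*$-torsion points $P$. The sum is the value of a model divisor. By Proposition \ref{equi}(1), applied to $[2]$, it suffices to test one very general point. The relation is transitive, and invariant under translation by $A[m]$.

Testing at a $\KK$-point gives $z\approx z^\tau$ for every $z$. Hence, for $T\in A[m]$,
\[
z(\cdot+T)\approx z^\tau(\cdot+\tau T)\approx z(\cdot+\tau T).
\]
Choose $T$ with $T'=\tau T-T\ne0$, and a non-zero function $u$ with $u(\cdot+T')=\zeta u$ for a root of unity $\zeta\ne1$. Then $c^ju\approx\zeta c^ju$ for all $j\in\Z$, which says
\[
\sum_v\bigl(\iota_v-|v(u(P))+j\iota_v|\bigr)^+=o(h).
\]
Sum over $|j|\le J$. Each place with $|v(u(P))|\le J\iota_v$ contributes exactly $\iota_v$. So $\deg\iota\le2\hgt(u(P))/J+o(h)$. Let $J\to\infty$.
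\end{proof}

\begin{lem}\label{descent}
Let $A/k(t)$ have dimension $g$, and let $P\in A(k(t))$. Suppose $A$ becomes semistable over a Galois cover $\mathcal X\to\PP^1$, with bad places $\Sigma$ and Hodge bundle $\omega$. Put $w=\max(0,\deg\Omega_{\mathcal X}(\Sigma))$. There is a constant $C(p,g)$ with the following property. If $\deg\omega>C(p,g)w$, then some quotient of $A$ by an infinitesimal subgroup descends, with the image of $P$, to an abelian variety over $k(t^p)$ of smaller stable height.
\end{lem}
\begin{proof}
Let $\mathcal H\supset\omega$ be the logarithmic de Rham bundle. It carries the Gauss--Manin connection and horizontal maps $\mathsf F:\Fr^*\mathcal H\to\mathcal H$ and $\mathsf V:\mathcal H\to\Fr^*\mathcal H$ \cite{FC,KT}. We have $\mathsf V\mathsf F=0$, the generic kernel of $\mathsf F$ is $\Fr^*\omega$, and $\mathsf V|_\omega$ is dual to the $p$-th power map of $\Lie A$. In rank at most $2g$, pull-back by Frobenius multiplies extreme slopes by $p$, up to an error of at most $2gw$ \cite{Langer}.

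The largest slope of $\mathcal H$ is at least $\deg\omega/g$, and the smallest is at most $0$. So, for suitable $C(p,g)$, there are consecutive Harder--Narasimhan slopes $\mu>\mu'$ with $\mu>p\max(\mu',0)+4gw$. Let $M_0$ be the step with slopes at least $\mu$. Comparing slopes shows that $M_0$ is horizontal and $\mathsf VM_0\subset\Fr^*M_0$.

Put $M_{j+1}=\mathsf F(\Fr^*M_j)$. The least slopes of the $M_j$ grow geometrically, so there is a last non-zero one. Its saturation $M$ lies in $\omega$, is horizontal, satisfies $\mathsf VM\subset\Fr^*M$, and has all slopes greater than $w$. It is also Galois invariant. So $M^\perp$ is the Lie algebra of a subgroup scheme of $A$ of height one. Let $B$ be the quotient.

The kernel of $H^1_{\rm dR}(B)\to H^1_{\rm dR}(A)$ has dimension $\dim M^\perp$. Thus the preimage of $M$ has dimension at most $g$, and it equals $\omega_B$. Hence $\omega_B$ is horizontal and the Kodaira--Spencer class of $B$ vanishes. So $\partial$ has a unique lift to $B$ tangent to the origin, and its $p$-th power is zero. By Cartier descent, $B$ comes from an abelian variety $B_0$ over $k(t^p)$.

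Over $\mathcal X$ there is an exact sequence $0\to\Fr^*(\omega/M)\to\omega_B\to M\to0$ \cite{YuanH}. Therefore $p^{-1}\deg\omega_B=\deg\omega-(1-1/p)\deg M$, and $B_0$ has smaller height.

The failure of a point of $B$ to be tangent to the lift of $\partial$ is a linear map $\omega_B\to\Omega_{\mathcal X}$ at the generic point, and it is additive in the point. It is regular where the point lies in the identity component of the N\'eron model. By Raynaud uniformization, the local points are generated by these and by the values of cocharacters at a uniformizer, which give simple poles. So it is a map $\omega_B\to\Omega_{\mathcal X}(\Sigma)$; compare \cite{Ros}. For the image of $P$ it vanishes on $\Fr^*(\omega/M)$, since the image of $P$ in $A^{(p)}$ descends. It then factors through $M$, and it is zero by slopes. So the image of $P$ descends.
\end{proof}

\begin{prop}\label{torsion}
There is an integer $M=M(p,g,\gamma)\geq1$ such that $M\cdot A(K)_{\rm tors}\subset A^c$ for every abelian variety $A/K$ of dimension $g$.
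\end{prop}
\begin{proof}
Replacing $t$ by a $p$-power root, we may assume $K/k(t)$ is separable. Dividing by $A^c$ and taking the Weil restriction, we may assume $K=k(t)$ and $A^c=0$. Let $g$ be least such that the orders of torsion points are unbounded, and take orders $n_i\to\infty$.

Among the pairs of this dimension with $A_i^c=0$ and $P_i$ of order $n_i$, choose $(A_i,P_i)$ of least stable height $h_i$. These heights are positive and have bounded denominators \cite{MB}, so the least one exists, and $(h_i)$ is comparable to a scale $h\ge1$. By minimality of $g$, the $A_i$ are simple for large $i$.

By Zarhin's trick, $(A_i\times A_i^\vee)^4$ is principally polarized. Embed it by the canonical symmetric bundle in four times the polarization, and take the ultraproduct. The Hodge bundle is ample on the minimal compactification of the moduli space \cite{FC}. So in suitable coordinates over $\Kb$, all $*$-torsion points have height $O(h)$.

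Let $A'$ be the identity component of the closure of the standard multiples of $(P_i)$. Normalize coordinates on its linear span by a projective frame of these multiples. Then $A'$ is defined over $\KK_h$, so Lemma \ref{diff} applies to it. Each $A'_i$ is isogenous to a positive power of $A_i$.

Fix a prime $\ell\ge3$, $\ell\ne p$. Over $\KK(A'[\ell])$ the $A_i$ are semistable, with bad places $\Sigma$, and the genus is $o(h)$ by Lemma \ref{diff}. Let $m$ be prime to $\ell p$. By the same lemma, only $o(h)$ places of $\Sigma$ ramify in the $m$-torsion of $A'$. At the others, the monodromy pairing of $(A'\times A'^\vee)^4$ is divisible by $m$. So there the moduli map to a smooth projective toroidal compactification of level $\ell$ meets the boundary with multiplicity at least $m$ \cite[Chapter IV]{FC}. That map has degree $O(h)$, so there are $O(h)/m$ such places.

Letting $m\to\infty$ gives $w=o(h)$. Then Lemma \ref{descent} contradicts the minimality of $h_i$.
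\end{proof}

\subsection{Proof of uniform boundedness}

\begin{thm}\label{main}
Let $k$ be algebraically closed of characteristic $p>0$, and let $[K:k(t)]\le\gamma$. Let $X\subset\PP^N_K$ be a geometrically normal variety and $\phi:X\to X$ a tame morphism over $K$ with $\phi^*\mathcal O(1)\cong\mathcal O(d)$, $d\geq2$. There is a constant $C$, depending only on $p$, $\gamma$, $N$, $d$ and $\deg X$, with the following property. There are an integer $1\le m\le C$ and at most $C$ isotrivial subvarieties $Y_j\subset X_{\overline K}$, with $\phi^m(Y_j)=Y_j$, such that
\[
\phi^m(P)\in\bigcup_jY_j\quad\text{for every preperiodic point }P\in X(K).
\]
\end{thm}
\begin{proof}
We may assume $K/k(t)$ is separable. Suppose that for each $i$ there is an example in which $C=i$ fails. The examples lie in a bounded family, so their ultraproduct is a tame system over a finite separable extension of $\KK$. Let $V$ be its Weil restriction to $\KK$. Geometrically $V$ is a product of conjugates, so it is normal, polarized and tame. Let $S$ be its set of $*$-preperiodic $\KK$-points.

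Periodic subvarieties of $V$ are tame. Indeed, the monodromy group of $\phi^n$ lies in an iterated wreath product, so its order is prime to $p$. The residue extensions of the Galois closure are therefore Galois, and their groups are subquotients of it.

Call a subset of $S$ \emph{covered} if a standard iterate sends it into finitely many ultraproducts of isotrivial subvarieties of standard period. The degrees of these subvarieties may be unbounded. By Lemma \ref{iso}(2), it suffices to show that $S$ is covered.

Let $W\subset V$ be a periodic subvariety in which $S$ is dense. We show that $S\cap W$ is covered outside a proper closed subset. Pass to an iterate. By Theorem \ref{special} and Lemma \ref{join}, a finite equivariant cover $\widetilde W$ of $W$ has a dense open subset $U_s$ with a tower
\[
U_s\to U_{s-1}\to\dots\to U_0\subset Y\times A .
\]
Here each $U_{j+1}$ is open in a finite flat $U_j$-scheme or in $U_j\times\mathbb G_m$. By Lemma \ref{const}, $\beta^n-1$ is an isogeny for all $n\ge1$, so no eigenvalue of $\beta$ is a root of unity.

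A very general $P\in S\cap W$ lifts to a $*$-preperiodic point of $U_s$ of bounded degree over $\KK$. By Lemma \ref{open}, its image in $A$ is $*$-torsion. By Proposition \ref{torsion}, this image is represented by points of $A_i^c+A_i[M]$, for a standard $M$ independent of $P$.

At the index $i$, consider the preimage in $U_s$ of $Y_i\times(A_i^c+A_i[M])$. It has a bounded number of components, all of the same dimension. The set $Y_i\times(A_i^c+A_i[M])$ is forward invariant. So a component through the lift of a very general point is mapped densely onto another such component, and it becomes periodic after boundedly many steps, with bounded period.

A periodic coset of $A_i^c$ has a periodic point and is covered by the constant trace of $A_i$, so it is isotrivial. The function field of a periodic component is obtained from that of the product of $Y_i$ with such a coset by the steps of the tower. It is therefore isotrivial by Lemma \ref{iso}, and so is its image in $W_i$. These images cover all very general points of $S\cap W$. By saturation, the points they fail to cover are not dense.

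Finally, suppose $Z\subset V$ is a minimal closed set with $\phi(Z)\subset Z$ such that $S\cap Z$ is not covered. By minimality, $S\cap Z$ is dense in $Z$ and $\phi(Z)=Z$, so the components of $Z$ are periodic. Hence $S\cap Z$ is covered outside a proper closed subset $T$. The set $T'=\bigcap_{n\geq0}\phi^{-n}T$ is a finite intersection, and $S\cap T'$ is covered by minimality. Every other point of $S\cap Z$ leaves $T$ within a bounded number of steps. So $S\cap Z$ is covered, a contradiction.
\end{proof}

\section{Consequences}\label{consequences}
In this section $\phi:\PP^N\to\PP^N$ is a tame morphism of degree $d\ge2$ over $K$. This includes every morphism of degree $d$ when $p>d^N$. Constants depend only on $p$, $N$, $d$ and $\gamma$.

\subsection{Morphisms of projective space}

\begin{cor}\label{count}
If $\phi$ has no isotrivial periodic subvariety of positive dimension over $\overline K$, then it has at most $C(p,N,d,\gamma)$ preperiodic points in $\PP^N(K)$.
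\end{cor}
\begin{proof}
The $Y_j$ of Theorem \ref{main} are points, and each has at most $d^{Nm}$ preimages under $\phi^m$.
\end{proof}

\subsection{Dynatomic cycles and curves}
As in \cite{Hutz}, let $\Phi_n(\phi)$ be the zero-cycle of fixed points of $\phi^n$, and let $\Phi_n^*(\phi)=\sum_{j\mid n}\mu(n/j)\Phi_j(\phi)$ be the $n$-th dynatomic cycle.

\begin{cor}\label{dyn}
There is a constant $C$ such that, for $n>C$, every $K$-rational point of primitive period $n$ lies on an isotrivial periodic subvariety of positive dimension. If also $p\nmid n$, the same holds for every $K$-rational point of multiplicity one in $\Phi_n^*(\phi)$.
\end{cor}
\begin{proof}
The cycle of such a point meets some $Y_j$. If $Y_j$ is a point, then $n\le m$. Otherwise the point lies on a forward image of $Y_j$. By \cite[Theorem 3.1]{Hutz}, a point of multiplicity one has primitive period $n$ when $p\nmid n$.
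\end{proof}

The \emph{dynatomic curves} of $\phi$ are the curves over $k$ with function fields $K(P)$, one for each Galois orbit of preperiodic points $P$. The last corollary is an analogue in characteristic $p$, and in every dimension, of the gonality conjecture \cite[Conjecture 10.13]{Survey} studied over $\mathbb C$ in \cite{JX}.

\begin{cor}\label{gon}
Under the hypothesis of Corollary \ref{count}, only finitely many dynatomic curves of $\phi$ have gonality below any given bound.
\end{cor}
\begin{proof}
If $K(P)$ has gonality at most $\gamma'$, apply Corollary \ref{count} over $K(P)$. The orbit of $P$ then has at most $C(p,N,d,\gamma')$ points. Only finitely many points have orbits of bounded size.
\end{proof}

\end{document}
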